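# $L^2$-HARMONIC 1-FORMS AND ENDING LAMINATIONS OF HYPERBOLIC 3-MANIFOLDS

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a hyperbolic 3-manifold with finitely generated fundamental group. With no assumption on injectivity radius, cusps or compressibility, we determine from the topology and the ending laminations of $M$:

1. its space of $L^2$-harmonic 1-forms;
2. whether its Laplacian on coexact 1-forms has a spectral gap.

Lyapunov exponents decide the first question for almost every ending lamination. Contrary to a conjectural algorithm of Lott, they do not decide the second.

## 1. Introduction

On a closed manifold, the kernel of the Hodge Laplacian is a topological invariant and zero is isolated from the rest of the spectrum. On an open manifold, both statements can fail because of the geometry at infinity. For hyperbolic 3-manifolds this geometry is encoded by end invariants, and one would like to read the bottom of the spectrum from them.

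Throughout, $M$ is a complete connected oriented noncompact hyperbolic 3-manifold whose fundamental group is finitely generated and nonabelian. Cohomology has real coefficients. We consider two questions raised by Lott [Lo].

1. What is the space $\mathrm{Ker}(\triangle_1)$ of $L^2$-harmonic 1-forms?
2. Is zero absent from the spectrum of $\delta d$ on $\Lambda^1(M)/\mathrm{Ker}(d)$? If so, we say that $M$ *has a gap*.

Mazzeo and Phillips answered both when $M$ is geometrically finite [MP]. Lott showed that there is no gap when the injectivity radius is zero. His other results assume positive injectivity radius and incompressible ends. Under these assumptions he proved that $\mathrm{Ker}(\triangle_1)$ is finite-dimensional, reduced Question 2 to the closedness of the image of an ordinary differential operator, and gave a sufficient condition for a gap. Assuming a gap as well, he computed $\mathrm{Ker}(\triangle_1)$.

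Later work has concentrated on manifolds of finite volume. Brock and Dunfield estimated harmonic forms in Margulis tubes [BD]. Abdurrahman, Adve, Giri, Lowe and Zung related uniform gaps to exponential growth of homology in long product regions [AAGLZ]. We do not know of an earlier answer to Question 1 for degenerate ends of zero injectivity radius.

Let $K$ be a compact core of $M$. The rest of $M$ splits into *ends* $U\cong[0,\infty)\times S$, with $S\subset\partial K$. Each end is a rank-two cusp, a flare or a degenerate end. Let $L(U)\subset \mathrm H^1(S)$ consist of the classes of closed $L^2$ 1-forms on $U$. Let $n_{\rm fl}$ be the number of flares, and put

$$V=\{v\in \mathrm H^1(M): v|_S\in L(U)\text{ for every end }U\}.$$

In Section 3 we prove

**Proposition 1.** *There is an exact sequence*

$$0\longrightarrow \mathbb R^{\max(n_{\rm fl}-1,0)}\longrightarrow \mathrm{Ker}(\triangle_1)\longrightarrow V\longrightarrow 0 .$$

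*In particular, $\dim\mathrm{Ker}(\triangle_1)<\infty$. If $U$ is a flare or a rank-two cusp then $L(U)=0$. If $U$ is degenerate then $L(U)$ is an isotropic subspace of $\mathrm H^1(\overline S)$, where $\overline S$ is $S$ with its boundary capped off.*

If $M$ has no cusps, put $L_1=\mathrm{Im}(\mathrm H^1(K)\to \mathrm H^1(\partial K))$ and $L_2=\bigoplus_U L(U)$. Restriction to $\partial K$ gives

$$0\longrightarrow \mathrm{Im}\big(\mathrm H^1(K,\partial K)\to \mathrm H^1(K)\big)\longrightarrow V\longrightarrow L_1\cap L_2\longrightarrow 0. \tag{1.1}$$

This is Lott's sequence, freed of his three hypotheses.

It remains to compute $L(U)$ from the ending lamination $\lambda$. When $S$ is closed and the geometry is bounded, Lott found that $v\in L(U)$ if and only if $\int_0^\infty\|v\|_t^2\,dt<\infty$. Here $\|\cdot\|_t$ is the Hodge norm along a Teichmüller ray $X_t$ towards $\lambda$. In general this criterion is false, because thin parts create long-range interactions.

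Minsky's model associates to $\lambda$ a simplicial complex $\mathcal B$ with a family of flat *walls* $W$. For a 1-cocycle $a$ on $\mathcal B$, put

$$\mathcal E(a)=\sum_{\text{edges }e}a(e)^2+\sum_W\ \sum_{c\subset W}\frac{a(c)^2}{|c|^4}. \tag{1.2}$$

The last sum is over homotopy classes of edge paths in $W$, up to an explicit length. In Section 4 we prove

**Proposition 2.** *For every degenerate end, a class $v\in \mathrm H^1(S)$ lies in $L(U)$ if and only if it is represented by a cocycle with $\mathcal E(a)<\infty$. Equivalently, $\sup_k Q_k(v)<\infty$, where $Q_k(v)$ is the minimum, over cocycles representing $v$, of the sum of the first $k$ terms of (1.2).*

Each $Q_k$ is a quadratic form found by solving a finite least-squares problem. We do not have a closed formula for $L(U)$ that covers every $\lambda$. We do have one in the next two cases, which are treated in Sections 4 and 5.

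**Proposition 3.** *Let $S$ be a one-holed torus and let $\lambda$ have slope $\theta$, with continued fraction convergents $p_n/q_n$. If*

$$\sum_n \frac{\log q_{n+1}}{q_n^2}<\infty \tag{1.3}$$

*then $L(U)$ is the line spanned by $v_\theta(p,q)=q\theta-p$. Otherwise $L(U)=0$.*

**Proposition 4.** *1. Let $S$ be closed. For almost every Teichmüller ray, with respect to the Masur–Veech measure, $L(U)$ is Lagrangian and consists of the classes for which $\|v\|_t$ decays exponentially.*

*2. If $M$ has no cusps and its tuple of ending laminations lies outside a certain Lebesgue null set, then*

$$\dim\mathrm{Ker}(\triangle_1)=\max(n_{\rm fl}-1,0)+\mathrm{rank}\big(\mathrm H^1(K,\partial K)\to \mathrm H^1(K)\big).$$

We turn to Question 2. In Section 6 we prove that Lott's sufficient condition is also necessary, and that it can be tested on time intervals of one fixed length.

**Proposition 5.** *$M$ has a gap if and only if it has positive injectivity radius, it has no flares, and each end satisfies the following equivalent conditions.*

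*1. There are $\tau,t_0>0$ such that $\max(\|v\|_{t-\tau},\|v\|_{t+\tau})\ge 2\|v\|_t$ for all $v\in \mathrm H^1(S)$ and $t\ge t_0$.*

*2. There are a splitting $\mathrm H^1(S)=E_+\oplus E_-$ and constants $c,\kappa>0$ such that, for $t\ge s\ge0$ and $v_\pm\in E_\pm$,*

$$\|v_+\|_t\ge c\,e^{\kappa(t-s)}\|v_+\|_s,\qquad \|v_-\|_t\le c^{-1}e^{-\kappa(t-s)}\|v_-\|_s .$$

Positivity of the injectivity radius is itself a condition on the end invariants. It means that there are no cusps and that each ray $X_t$ stays in a compact part of moduli space [Mi1, Mi2, Ra1].

Lott proposed an algorithm for Question 2 in the case of positive injectivity radius [Lo, Section 7]. Let $F_0\subset \mathrm H^1(S)$ be the space of classes which grow subpolynomially along a leaf of the ending foliation. The prediction is that, in most cases, there is a gap exactly when $\dim F_0$ equals the genus of $S$ for every end. No measure is specified there. In Section 6 we show that the prediction can fail almost surely.

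**Proposition 6.** *Let $\mathbf m$ be a compactly supported ergodic probability measure for the Teichmüller flow. Suppose that its support contains a closed geodesic whose monodromy has an eigenvalue of modulus one on $\mathrm H^1(S)$. Then the doubly degenerate manifold of $\mathbf m$-almost every geodesic has no gap. In genus two there is such a measure for which, almost surely, both ending foliations are orientable and have $\dim F_0=2$.*

Section 2 collects the geometric input. Proposition 1 does not use model manifolds, and Propositions 5 and 6 use only models of bounded geometry. Propositions 2–4 are proved for Minsky's model and pass to $M$ by the biLipschitz model theorem. For compressible ends, the full proof of that theorem is in Bowditch's manuscript [Bo]. Numbered references to [Lo] follow the arXiv version.

## 2. Hyperbolic 3-Manifolds

We write $A\asymp B$ when $A/B$ is bounded above and below by positive constants.

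A rank-one cusp has the form $\{(x,y,z):z\ge1\}/(x\sim x+x_0)$, with metric $z^{-2}(dx^2+dy^2+dz^2)$. By tameness [Ag, CG], there is a compact core $K$ with product complement which meets each rank-one cusp in a boundary annulus centered at $y=0$, and each rank-two cusp in its boundary torus.

Let $K^+$ be the union of $K$ and the annuli $\{y=0\}$ in the rank-one cusps. The *ends* are the pieces $U\cong[0,\infty)\times S$ obtained by cutting along $K^+$. Thus $U$ contains a *half-cusp* $\{y\ge0\}$ for each component of $\partial S$. An end which is not a rank-two cusp is of one of two kinds.

**Flares.** A geometrically finite end is biLipschitz to $[0,\infty)\times\Sigma$ with metric $dt^2+e^{2t}d\sigma^2$, where $(\Sigma,d\sigma^2)$ is a complete hyperbolic surface of finite area [EM].

**Degenerate ends.** Such an end contains an exiting sequence of surfaces of bounded area which are homotopic to the level surface [Ca]. They cut off sets $\Omega_j\subset U$ of finite volume and uniformly bounded boundary area. Every compact subset of $U$ lies in all but finitely many $\Omega_j$.

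We next recall Minsky's model $\mathcal U$ of a degenerate end with ending lamination $\lambda$ [Mi3, Sections 8 and 9]. Choose a marking $\mu_0$ of $S$, a hierarchy from $\mu_0$ to $\lambda$, and a resolution $\mu_0,\mu_1,\dots$ of the hierarchy [MM2]. Consecutive markings are a bounded distance apart. Their base pants decompositions are equal or differ by an elementary move. The model has three kinds of pieces.

1. There is a *block* for each move which changes the base. We count the compact initial part of the model as one more block. Blocks have finitely many isometry types and are glued along the pairs of pants that occur in the bases. Their union is $\mathcal B$. We triangulate it using finitely many patterns for the blocks.

2. There is a *tube* $T_\gamma$ for each base curve $\gamma$ not in $\mu_0$. It is a hyperbolic tube of radius $R_\gamma$ about a closed geodesic. Its boundary is a flat torus in $\partial\mathcal B$, made of $m_\gamma$ annuli of fixed size from the adjacent blocks. Let $d_\gamma$ be the distance from $\mu_0$ to $\lambda$ in the annular complex of $\gamma$, and put $D_\gamma=m_\gamma+d_\gamma$. By [Mi3, Theorem 9.1], the length of the meridian is
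$$2\pi\sinh R_\gamma\asymp D_\gamma. \tag{2.1}$$

3. There is a half-cusp for each component of $\partial S$. It is attached to $\mathcal B$ along a flat half-infinite annulus.

The *walls* are the flat tori and annuli in 2 and 3. Put $D_W=D_\gamma$ if $W=\partial T_\gamma$, and $D_W=\infty$ if $W$ is an annulus. In (1.2), $c$ runs over the homotopy classes, relative to endpoints, of edge paths in $W$ whose minimal number of edges $|c|$ satisfies $1\le|c|\le D_W$.

**Model theorem.** *After removing initial pieces, $U$ and $\mathcal U$ are biLipschitz homeomorphic, compatibly with the identification of their level surfaces with $S$.*

For ends which are incompressible relative to the cusps this is due to Brock, Canary and Minsky [Mi3, BCM]. For the general case see [Bo], and for manifolds without cusps see also the appendix of [Mj]. A biLipschitz map of horospherical annuli extends over half-cusps by preserving $z$, so the statement includes the half-cusps.

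If $M$ has positive injectivity radius, there is an older model. Each degenerate end is biLipschitz to the universal curve over a Teichmüller ray which is precompact in moduli space. This is [Mi1], extended to compressible ends in [Oh1], and put in biLipschitz form by the argument of [Lo, Proposition 15].

## 3. Reduced $L^2$-Cohomology

Let $\mathcal Z$ be the space of closed $L^2$ 1-forms on $M$, and let $\mathcal Z_0$ be the closure of $dC_c^\infty(M)$. Then $\mathrm{Ker}(\triangle_1)\cong\mathcal Z/\mathcal Z_0$. Periods are continuous on $\mathcal Z$, so elements of $\mathcal Z_0$ are exact. By completeness,

$$f\in L^2(M)\ \text{ and }\ df\in L^2(M)\quad\Longrightarrow\quad df\in\mathcal Z_0. \tag{3.1}$$

For each end $U$, define a Lipschitz function $\psi_U$ on $M$ to be $\min(1,\max(0,\mathrm{dist}(\cdot,K^+)-1))$ on $U$ and zero elsewhere. Then $\psi_U=1$ on $U- K'$, where $K'$ is the union of a compact set and a wedge $\{|y|\le cz\}$ in each rank-one cusp. The volume of $K'$ is finite.

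**Lemma 1.** *If $f$ is locally in the Sobolev space $H^1$ on $U$ and $df\in L^2(U\cap K')$, then $f\in L^2(U\cap K')$.*

*Proof.* On a wedge use the coordinates $x$, $w=y/z$ and $s=\log z$. The volume form is $e^{-s}dx\,dw\,ds$ and $\partial_s$ has bounded length. The trace of $f$ on the compact set $\{s=0\}$ is square-integrable. Now apply Hardy's inequality

$$\int_0^\infty|f(s)-f(0)|^2e^{-s}ds\le4\int_0^\infty|f'(s)|^2e^{-s}ds$$

for each $(x,w)$. □

**Lemma 2.** *Every class in $L(U)$ vanishes on $\partial S$. If $U$ is a flare or a rank-two cusp then $L(U)=0$.*

*Proof.* A closed form with a nonzero period in a cusp or half-cusp has squared norm at least a positive multiple of $\int_1^\infty dz/z=\infty$. On a flare, the squared norm of $\alpha$ is at least a positive multiple of $\int_0^\infty\|\alpha|_{\{t\}\times\Sigma}\|^2_{L^2(\Sigma)}dt$. If $[\alpha]\neq0$, the integrand is bounded below by a positive constant. □

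Given $v\in L(U)$, we can therefore choose a smooth closed representative $\beta$ which vanishes in the cusps. There is an $f_U$ with $\beta+df_U\in L^2(U)$. By Lemma 1,

$$\alpha=\beta+d(\psi_Uf_U)\in L^2(U), \tag{3.2}$$

and $\alpha=\beta$ near $K^+$. The same cutoff shows that $L(U)$ does not change when an initial piece of $U$ is removed. So the model theorem gives $L(U)=L(\mathcal U)$.

**Lemma 3.** *$L(U)$ is isotropic in $\mathrm H^1(\overline S)$.*

*Proof.* Represent $v_1,v_2\in L(U)$ by forms $\alpha_1,\alpha_2$ as in (3.2). They vanish near the cutting annuli. Let $\eta_j$ be compactly supported 1-Lipschitz functions on $M$ which equal one on an exhaustion. For large $j$, Stokes' theorem gives

$$v_1\cdot v_2=\pm\int_Ud\eta_j\wedge\alpha_1\wedge\alpha_2 .$$

The right side tends to zero, because $\alpha_1\wedge\alpha_2$ is integrable. □

*Proof of Proposition 1.* The image of $\mathcal Z/\mathcal Z_0\to \mathrm H^1(M)$ is contained in $V$. Conversely, represent $v\in V$ by a smooth closed form $\beta$ on $M$ which vanishes in the cusps, and choose $f_U$ as above. Then $\beta+\sum_Ud(\psi_Uf_U)$ lies in $\mathcal Z$ and represents $v$. So the image is $V$.

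The kernel consists of the forms $df\in L^2(M)$ modulo $\mathcal Z_0$. We compute it by the usual distinction between parabolic and nonparabolic ends; compare [Cr].

On a flare $U$, the energy of $f$ is comparable to

$$\int_0^\infty\big(\|d_\Sigma f_t\|^2+e^{2t}\|\partial_tf_t\|^2\big)\,dt,$$

with norms in $L^2(\Sigma)$. By the Poincaré inequality on $\Sigma$, we have $f_t\in L^2(\Sigma)$. The second term shows that $f_t$ converges in $L^2(\Sigma)$ as $t\to\infty$. The first term shows that the limit is a constant $f(U)$. Hardy's inequality gives

$$\|f-f(U)\|_{L^2(U)}\le C\|df\| .$$

Combining this with the Poincaré inequality on a compact connected set, we see that the differences $f(U)-f(U')$ are continuous functions of $df$. Hence they vanish on $\mathcal Z_0$. Linear combinations of the $\psi_U$ realize all possible values of $(f(U))_U$. It remains to show that $df\in\mathcal Z_0$ whenever $f(U)=0$ for every flare.

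Truncations of $f$ converge to $f$ in energy and are still square-integrable on the flares. So we may assume that $f$ is bounded. Write

$$f=\Big(1-\sum_U\psi_U\Big)f+\sum_U\psi_Uf .$$

Every term has finite energy. The first term, and the terms belonging to flares and rank-two cusps, are in $L^2(M)$. Their differentials lie in $\mathcal Z_0$ by (3.1).

Let $U$ be degenerate. Let $\chi_j(x)$ be the proportion of the unit ball about a lift of $x$ to $H^3$ which lies over $\Omega_j$. Then $0\le\chi_j\le1$ and $\int\chi_j=\mathrm{vol}(\Omega_j)<\infty$. Moving the ball by a Killing field and applying the divergence theorem gives

$$\|d\chi_j\|_{L^\infty}\le C,\qquad\|d\chi_j\|_{L^1}\le C\,\mathrm{area}(\partial\Omega_j).$$

Thus $d\chi_j$ is bounded in $L^2$. Also, $\chi_j$ is eventually one on each compact subset of the support of $\psi_U$. By (3.1), the forms $d(\chi_j\psi_Uf)$ lie in $\mathcal Z_0$. They are bounded in $L^2$ and converge locally, hence weakly, to $d(\psi_Uf)$. As $\mathcal Z_0$ is weakly closed, $d(\psi_Uf)\in\mathcal Z_0$.

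This proves exactness. The other assertions are Lemmas 2 and 3. □

## 4. Reduction to a Network

The main step is to express the energy in a thin part in terms of boundary values. The following lemma is a version of the classical trace theorem for weighted Sobolev spaces, with constants independent of the tube.

Let $T$ be a tube of radius $R\ge3$, or a rank-one cusp, in which case we put $R=\infty$. Let $W$ be its flat boundary. Let $u$ be a function on $\widetilde W=\mathbb R^2$ which changes by constants under deck transformations. For $h\in\mathbb R^2$, the difference $\nabla_hu=u(\cdot+h)-u$ descends to $W$. With norms in $L^2(W)$, put

$$J(u)=\int_{|h|\le e^{R-1}}\frac{\|\nabla_hu\|^2}{(1+|h|)^4}\,dh .$$

**Lemma 4.** *There is an absolute constant $C$ with the following properties.*

*1. If $\alpha$ is a closed $L^2$ form on $T$ and $u$ is the boundary value of a primitive of $\alpha$, then $J(u)\le C\|\alpha\|^2_{L^2(T)}$.*

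*2. Suppose that $u$ is Lipschitz and, if $T$ is a tube, that $du$ has zero period on the meridian. Then $du$ extends to a closed form $\alpha$ on $T$ with $\|\alpha\|^2_{L^2(T)}\le C(\|du\|^2+J(u))$.*

*Proof.* Let $s$ be the distance from $W$. On the shell $0\le s\le R-1$ the metric is uniformly biLipschitz to $ds^2+e^{-2s}g_W$. On the universal cover of the shell, write $\alpha=df$ and $f_s=f(\cdot,s)$. The energy of the shell is comparable to

$$\int_0^{R-1}\big(\|d_Wf_s\|^2+e^{-2s}\|\partial_sf_s\|^2\big)\,ds. \tag{4.1}$$

1\. Join $x$ to $x+h$ by descending to depth $\sigma$, translating by $h$ and coming back up. This gives

$$\|\nabla_hu\|\le2\int_0^\sigma\|\partial_sf_s\|\,ds+|h|\,\|d_Wf_\sigma\| .$$

For $|h|\le1$, average over $\sigma\in[0,1]$. For $|h|\ge1$, take $\sigma=\log|h|$. In polar coordinates the measure $|h|^{-4}dh$ becomes $2\pi e^{-2\sigma}d\sigma$. The contribution of the second term is then bounded by the first term of (4.1). The contribution of the first term is bounded by the second term of (4.1), by Hardy's inequality

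$$\int e^{-2\sigma}\Big(\int_0^\sigma\phi\Big)^2d\sigma\le\int e^{-2s}\phi(s)^2ds .$$

2\. Let $\rho_r$ be the rescaling to radius $r$ of a fixed smooth probability density on the unit disk. Put $f_s=\rho_{r(s)}*u$, where $r(s)=s$ for $s\le1$ and $r(s)=e^{s-1}$ for $s\ge1$. The region $s\le1$ contributes at most $C\|du\|^2$ to (4.1).

The first derivatives of $\rho_r$, in space and in $r$, have integral zero and are $O(r^{-3})$. So for $s\ge1$ and $r=r(s)$,

$$\|d_Wf_s\|^2+e^{-2s}\|\partial_sf_s\|^2\le Cr^{-4}\int_{|h|\le r}\|\nabla_hu\|^2dh .$$

Integrating against $ds=dr/r$ gives at most $CJ(u)$. This finishes the proof for a cusp.

For a tube, let $\varrho=R-s$ be the distance from the core. As the meridian period vanishes, $f$ is defined on the part $\varrho\ge1$ of the universal cover of $T$. Let $\bar f$ be its average under rotations about the axis. On $1\le\varrho\le2$, replace $f$ by $\bar f+(\varrho-1)(f-\bar f)$. On $\varrho\le1$, use the reflection of $\bar f$ under $\varrho\mapsto2-\varrho$.

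These operations commute with deck transformations. By the Poincaré inequality on the rotation circles, which have bounded length here, they increase the energy by a bounded factor at most. □

We compare $J$ with (1.2). Let $\mathcal E_W(a)$ be the inner sum belonging to a wall $W$, and let $u$ be a piecewise linear primitive of $a$ on $\widetilde W$. If $W$ bounds a half-cusp, we first double everything by reflection in $y=0$. This changes the quantities below by bounded factors. We claim that

$$\mathcal E_W(a)\asymp\|du\|^2+J(u). \tag{4.2}$$

Combinatorial and Euclidean distances between vertices of $\widetilde W$ are comparable. Moving the two arguments of $u(x+h)-u(x)$ to nearby vertices produces an error bounded by nearby values $|a(e)|$. As $(1+|h|)^{-4}$ is integrable, these errors contribute $O(\|du\|^2)$. Finally, the cutoffs $D_W$ and $e^{R-1}$ are comparable by (2.1). Doubling the cutoff changes $J$ by a bounded factor, since $\|\nabla_{2h}u\|\le2\|\nabla_hu\|$. This proves (4.2).

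Tubes with $R_\gamma<3$ come in finitely many triangulated shapes. For these, $\mathcal E_W(a)\asymp\sum_{e\subset W}a(e)^2$, and a cocycle with zero meridian period extends with comparable energy.

*Proof of Proposition 2.* Suppose that $a$ represents $v$ and $\mathcal E(a)<\infty$. Linear interpolation gives a closed form on $\mathcal B$ with squared norm at most $C\sum a(e)^2$. Its meridian periods vanish, because $v$ is a class on $\mathcal U$. By Lemma 4.2 and (4.2), it extends over the tubes and half-cusps with total energy at most $C\mathcal E(a)$. The extension represents $v$, since $\pi_1(\mathcal B)\to\pi_1(\mathcal U)$ is onto.

Conversely, let $\alpha$ be a closed $L^2$ form on $\mathcal U$ representing $v$. Let $f$ be a primitive on the universal cover of $\mathcal B$. Let $f'$ be the piecewise linear function whose value at each vertex is the mean of $f$ over the star of that vertex. Its coboundary descends to a cocycle $a$ representing $v$, and $f-f'$ descends to a function on $\mathcal B$. The Poincaré and trace inequalities, applied to finitely many local shapes, give

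$$\sum_ea(e)^2+\sum_W\|f-f'\|^2_{L^2(W)}\le C\|\alpha\|^2 .$$

On each wall, $J(f-f')\le C\|f-f'\|^2_{L^2(W)}$. By Lemma 4.1, $\sum_WJ(f)\le C\|\alpha\|^2$. Hence $\sum_WJ(f')\le C\|\alpha\|^2$, and (4.2) gives $\mathcal E(a)<\infty$.

For the last assertion, clearly $Q_k(v)\le\mathcal E(a)$ for every representative $a$. If $Q_k(v)$ is bounded then minimizing cocycles are bounded on each edge. A diagonal subsequence converges pointwise to a cocycle with the same periods. Its energy is finite by Fatou's lemma. □

From a given vertex of a wall there are $O(r^2)$ classes of paths with $|c|\le r$. Since $|a(c)|\le|c|\max|a(e)|$, we obtain for $W=\partial T_\gamma$ that

$$\mathcal E_W(a)\le C\,m_\gamma\log(2+D_\gamma)\,\max_{e\subset W}a(e)^2. \tag{4.3}$$

*Proof of Proposition 3.* Let $b_n$ be the partial quotients of $\theta$. The main geodesic $\gamma_0,\gamma_1,\dots$ of the hierarchy is a geodesic in the Farey graph, and we may take it to consist of convergents. It contains every convergent $p_n/q_n$ for which $b_{n+1}$ is large. There is one block $B_k$ for each edge $\gamma_k\gamma_{k+1}$. For $\gamma=p_n/q_n$ on the geodesic, $m_\gamma$ is bounded, $D_\gamma\asymp b_{n+1}$ and $|v_\theta(\gamma)|\asymp q_{n+1}^{-1}$.

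As $q_n$ grows at least exponentially, (1.3) is equivalent to

$$\sum_nq_n^{-2}\log(2+b_{n+1})<\infty. \tag{4.4}$$

Terms with bounded $b_{n+1}$ do not affect convergence.

Let $v\in L(U)$ be nonzero. Let $\ell$ be the length of the core of $T_\gamma$, and let $l$ be the longitudinal Fermi coordinate. The form $dl$ is closed, coclosed and tangent to $\partial T_\gamma$, so it minimizes the norm in its class. As in [BD, Lemma 6.1], every representative of $v$ has energy at least $2\pi v(\gamma)^2\ell^{-1}\log\cosh R_\gamma$ in $T_\gamma$. The area $2\pi\ell\sinh R_\gamma\cosh R_\gamma$ of the wall is comparable to one. By (2.1),

$$\sum_\gamma v(\gamma)^2D_\gamma^2\log(2+D_\gamma)<\infty .$$

In particular $v(\gamma_k)\to0$, which forces $v$ to be a multiple of $v_\theta$. Since $b_{n+1}/q_{n+1}\asymp q_n^{-1}$, we obtain (4.4).

Conversely, assume (4.4). Let $W_0$ be the wall of the half-cusp, and choose a cocycle $a$ representing $v_\theta$ which vanishes on $W_0$. Let $\Pi_k$ be the pair of pants shared by $B_{k-1}$ and $B_k$. It meets $W_0$ in one circle, and its periods are multiples of $v_\theta(\gamma_k)$. After adding the coboundary of a function which vanishes on $W_0$, we have $|a|\le C|v_\theta(\gamma_k)|$ on each $\Pi_k$.

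The subcomplex $\Pi_k\cup(B_k\cap W_0)\cup\Pi_{k+1}$ is connected. Extend a maximal tree in it to a maximal tree in $B_k$. Add a coboundary so that $a$ is unchanged on the subcomplex and vanishes on the new tree edges. As $\gamma_k$ and $\gamma_{k+1}$ generate $\mathrm H_1(B_k)$, we now have

$$|a|\le C\big(|v_\theta(\gamma_k)|+|v_\theta(\gamma_{k+1})|\big)\quad\text{on }B_k .$$

The predecessor of $\gamma=p_n/q_n$ is $p_{n-1}/q_{n-1}$, or possibly $p_{n-2}/q_{n-2}$ if $b_n=1$. In either case $|a|\le Cq_n^{-1}$ on both blocks adjacent to $T_\gamma$. By (4.3) and (4.4), $\mathcal E(a)<\infty$. □

**Example 1.** Let $S$ be closed of genus two. Let $\nu_+$ be the union of a separating curve $\delta$ and laminations of irrational slopes $\theta_1,\theta_2$ on the two complementary tori. Let $\nu_-$ be the image of $\nu_+$ under a mapping class which acts trivially on homology and does not fix $\delta$. There is a hyperbolic structure $M$ on $\mathbb R\times S$ with these end invariants [Oh2].

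It has no flares, and its two sides impose the same conditions on $\mathrm H^1(S)$. By Propositions 1 and 3, $\dim\mathrm{Ker}(\triangle_1)$ is the number of indices $i$ for which $\theta_i$ satisfies (1.3). Thus the existence of harmonic forms depends on a Diophantine condition.

On the other hand, $\|v_\theta\|_t$ is a constant multiple of $e^{-t}$ for every $\theta$. So the criterion $\int\|v\|_t^2dt<\infty$ does not extend to unbounded geometry.

**End of Example 1**

## 5. Generic Ending Laminations

In this section $S$ is closed of genus $g$. Write $L(\lambda)$ for $L(\mathcal U)$. Let $X_t$ be a Teichmüller ray towards $\lambda$, let $\nu_t$ be a shortest marking of $X_t$, and take $\mu_0=\nu_0$. Quasiconformal invariance of the Dirichlet integral gives

$$\|v\|_t\le e^{|t-s|}\|v\|_s. \tag{5.1}$$

Let $d_Y$ denote the distance between projections to the curve complex of a subsurface $Y$. We use the following facts [MM1, MM2, Ra2, RS].

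(a) In the curve complex of $S$, the path $t\mapsto\nu_t$ is an unparametrized quasigeodesic, which lies within a bounded distance $r$ of the path $n\mapsto\mu_n$. On intervals where $X_t$ is $\epsilon$-thick, it is a parametrized quasigeodesic with constants depending on $\epsilon$.

(b) A geodesic in the curve complex which stays at distance at least two from $\partial Y$ has projection to $Y$ of bounded diameter. Two markings for which all $d_Y$ are bounded are a bounded distance apart in the marking graph.

(c) The resolution is a quasigeodesic in the marking graph. Its bases, with repetitions deleted, form a quasigeodesic in the pants graph. We have $d_Y(\mu_0,\mu_n)\le d_Y(\mu_0,\lambda)+C$. If $\gamma$ is a base curve only at times between $i$ and $j$, then $d_\gamma\le d_\gamma(\mu_i,\mu_j)+C$.

(d) If $X_s$ and $X_t$ are $\epsilon$-thick, then the pants distance from $\nu_s$ to $\nu_t$ is at most $C(1+|t-s|)$. So is the sum of $\log d_\gamma(\nu_s,\nu_t)$ over the curves $\gamma$ for which this distance exceeds a fixed threshold.

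*Proof of Proposition 4.1.* By Treviño's theorem [Tr], the Lyapunov exponents of the Hodge norm on $\mathrm H^1(S)$ are nonzero for the Masur–Veech measure. So for almost every ray, the exponentially decaying classes form a $g$-dimensional space $E^s$. By Lemma 3, it suffices to prove that $E^s\subset L(\lambda)$.

*Step 1. Cross-sections of bounded size.* Fix $\epsilon$ so that the interior of the $\epsilon$-thick part of moduli space contains a closed geodesic. Let $w$ be large. Call $t\ge w$ *good* if the ray is $\epsilon$-thick on $[t-w,t+w]$. This condition has positive measure. By ergodicity [Ma], there are good times $t_k$ such that

$$\tau_k=t_{k+1}-t_k\ge w,\qquad\tau_k=o(t_k).$$

From now on, constants may depend on $w$.

Let $t$ be good and let $\mu_n$ be within $r+10$ of $\nu_t$ in the curve complex. We claim that $\mu_n$ is a bounded distance from $\nu_t$ in the marking graph.

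If $\partial Y$ is farther than $2r+20$ from $\nu_t$, then (b) bounds $d_Y(\mu_n,\nu_t)$. Otherwise, by (a) and the choice of $w$, the geodesics from $\mu_0$ to $\nu_{t-w}$ and from $\nu_{t+w}$ to $\lambda$ stay away from $\partial Y$. The markings $\nu_{t\pm w}$ are a bounded distance from $\nu_t$. So (b) bounds $d_Y(\mu_0,\nu_t)$ and $d_Y(\mu_0,\lambda)$, and then (c) bounds $d_Y(\mu_n,\nu_t)$. The claim follows from (b).

Choose $\mu_{n_k}$ within $r$ of $\nu_{t_k}$. By (a), the $n_k$ increase and the bases of the $\mu_{n_k}$ have no curves in common. Let $\gamma$ be a base curve of $\mu_{n_k}$. The preceding argument bounds $d_\gamma$. It also applies to every $\mu_n$ which has $\gamma$ in its base. By (c), there are boundedly many such $n$, so $D_\gamma$ is bounded.

Let $Z_k\subset\mathcal B$ be the union of the pairs of pants of $\mu_{n_k}$ and the walls of its base curves. The $Z_k$ are disjoint connected complexes of bounded size, each carrying $\mathrm H_1(S)$. The complex $Z_k$ and its homotopy class of maps to $S$ are determined by a bounded stretch of the resolution around $n_k$. Up to the mapping class group there are finitely many possibilities. Hence each $v$ is represented on $Z_k$ by a cocycle $a_k$ with

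$$|a_k|\le C\|v\|_{t_k}. \tag{5.2}$$

*Step 2. Extension between cross-sections.* Let $N_k$ be the union of $Z_k$, $Z_{k+1}$ and the blocks of the moves between $n_k$ and $n_{k+1}$. Then $N_{k-1}\cap N_k=Z_k$, and apart from finitely many, every wall lies in some $N_k$.

By (c) and (d), $N_k$ has at most $C\tau_k$ simplices. Summing over its walls, we have $\sum m_\gamma\le C\tau_k$ and $\sum\log(1+d_\gamma)\le C\tau_k$. Therefore

$$\prod_\gamma(2+D_\gamma)\le e^{C\tau_k}. \tag{5.3}$$

We seek a cocycle on $N_k$ which extends $a_k$ and $a_{k+1}$ and vanishes on the meridians. Such a cocycle exists: take any representative of $v$ and correct it by a coboundary.

The conditions form a linear system with integer coefficients in at most $C\tau_k$ unknowns. Each triangle gives a row of bounded norm. Each meridian gives a row of norm at most $CD_\gamma$. Choose a maximal nonsingular square submatrix and set the remaining unknowns equal to zero. The determinant has absolute value at least one. By Hadamard's inequality and (5.3), the cofactors are at most $e^{C\tau_k}$. Cramer's rule, together with (5.1) and (5.2), gives a solution with

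$$|a|\le e^{C\tau_k}\|v\|_{t_k}\quad\text{on }N_k .$$

Extend $a_1$ over the compact initial part by a representative of $v$. The solutions then fit together to form a cocycle on $\mathcal B$ which vanishes on all meridians. It defines a class in $\mathrm H^1(S)$, and restriction to $Z_1$ shows that this class is $v$. By (4.3),

$$\mathcal E(a)\le C_v+\sum_ke^{C\tau_k}\|v\|_{t_k}^2 .$$

If $v\in E^s$ then the sum converges, because $\tau_k=o(t_k)$ and $t_k$ grows at least linearly. Proposition 2 gives $v\in L(\lambda)$. □

*Proof of Proposition 4.2.* By the first part, $L$ is an almost everywhere defined measurable map from $\mathcal{PML}(S)$ to the Lagrangian Grassmannian of $\mathrm H^1(S)$. It is equivariant under the mapping class group. We show by a standard argument that the preimage of every proper algebraic subvariety is null.

Let $Z$ be an irreducible subvariety of least dimension whose preimage has positive measure. The preimages of its distinct translates $Z'$ under $\mathrm{Sp}(2g,\mathbb Z)$ have positive measure and meet in null sets. The set $\bigcup_{Z'}L^{-1}(Z')\times L^{-1}(Z')$ is invariant and has positive measure. The mapping class group is ergodic on $\mathcal{PML}\times\mathcal{PML}$ [Ma], so this set has full measure. Hence there is only one translate. Since $\mathrm{Sp}(2g,\mathbb Z)$ is Zariski dense in $\mathrm{Sp}(2g,\mathbb R)$, $Z$ is the whole Grassmannian.

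Now let $S_i$ be the surfaces of the degenerate ends of $M$, and put $H=\bigoplus_i\mathrm H^1(S_i)$. Then $L_2\subset H$, and $L_1\cap H$ is isotropic. Choose symplectic bases of the summands. An isotropic subspace meets at least one coordinate Lagrangian trivially, and every coordinate Lagrangian is a sum of Lagrangians of the summands. So the condition $L_1\cap L_2\ne0$ defines a proper subvariety of the product of the Lagrangian Grassmannians. By Fubini's theorem, it holds only on a null set of tuples of laminations. The formula now follows from Proposition 1 and (1.1). □

## 6. Unreduced $L^2$-Cohomology

Consider a Teichmüller ray and its Hodge norms. Following [Lo], let $\Gamma'$ be the space of maps $f:[0,\infty)\to \mathrm H^1(S)$ with $\int\|f(t)\|_t^2dt<\infty$. Let $\Gamma=\{f\in\Gamma':\partial_tf\in\Gamma'\}$, with the graph norm.

The next lemma belongs to Perron's theory of exponential dichotomies; see [Co]. The implication from condition 2 to surjectivity is Lott's Proposition 5. We include the short proof.

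**Lemma 5.** *The operator $\partial_t:\Gamma\to\Gamma'$ has closed image if and only if condition 1 of Proposition 5 holds, and if and only if condition 2 holds.*

*Proof.* Suppose that the image is closed. The kernel is finite-dimensional and consists of constant maps, so it meets the closed subspace $\{f(0)=0\}$ trivially. On this subspace we therefore have $\|f\|\le C\|\partial_tf\|$.

Fix $v$ and $t$. For $0\le s\le t-1$, apply the inequality to $f=\phi v$. Here $\phi$ equals one on $[t-s,t+s]$ and decreases linearly to zero on the two adjacent unit intervals. With $I(s)=\int_{t-s}^{t+s}\|v\|_u^2du$, (5.1) gives

$$I(s)\le C'\big(\|v\|_{t-s}^2+\|v\|_{t+s}^2\big)=C'I'(s).$$

Also $I(1)\ge e^{-2}\|v\|_t^2$. Hence $I'(s)\ge c\,e^{s/C'}\|v\|_t^2$ for $1\le s\le t-1$. Condition 1 follows on taking $s=\tau$ large.

Assume condition 1. For $v\ne0$, put $x_k=\|v\|_{t_0+k\tau}$. If $x_k\ge x_{k-1}$ for some $k\ge1$, then by induction $x_{j+1}\ge2x_j$ for all $j\ge k$. Otherwise the sequence decreases, and then $x_{k-1}\ge2x_k$ for all $k\ge1$.

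Let $E_-$ be the space of $v$ for which $\|v\|_t$ is bounded. Its nonzero vectors are exactly those of the second kind. Let $E_+$ be any complement. Each unit vector in $E_+$ satisfies the open condition $x_k>x_{k-1}$ for some $k$, and by compactness $k$ can be bounded uniformly. Together with (5.1), this gives condition 2.

Assume condition 2. Choose $\tau$ so that $ce^{\kappa\tau}-c^{-1}e^{-\kappa\tau}\ge1$. If $\|v_+\|_t=\|v_-\|_t=1$, then $\|v_++v_-\|_{t+\tau}\ge1$, and so $\|v_++v_-\|_t\ge e^{-\tau}$. Thus the projections onto $E_\pm$ are uniformly bounded in $t$. Given $f=f_++f_-\in\Gamma'$, put

$$F(t)=\int_0^tf_-(s)\,ds-\int_t^\infty f_+(s)\,ds .$$

Then $\partial_tF=f$ and $\|F(t)\|_t\le C\int_0^\infty e^{-\kappa|t-s|}\|f(s)\|_s\,ds$. By Young's inequality, $F\in\Gamma$. So $\partial_t$ is onto. □

*Proof of Proposition 5.* If the injectivity radius is zero, there is no gap by [Lo, Proposition 17]. If there is a flare, then $M$ contains arbitrarily large embedded balls. Zero lies in the coexact spectrum of $H^3$, so again there is no gap.

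In the remaining case, every end is biLipschitz to the universal curve over a Teichmüller ray which is precompact in moduli space. By [Lo, Propositions 12 and 13], $M$ has a gap if and only if $d$ has closed image from 1-forms to 2-forms on each end. This property depends only on the biLipschitz class of the end, so compressibility plays no further role. By [Lo, Proposition 19], it holds if and only if $\partial_t:\Gamma\to\Gamma'$ has closed image. Now apply Lemma 5. □

*Proof of Proposition 6.* A geodesic in the support of $\mathbf m$ determines a doubly degenerate manifold of positive injectivity radius [Mi2, Ra1]. Almost every forward orbit accumulates at every point of the support.

Suppose that the manifold of such an orbit has a gap. The inequality in condition 1 is closed and invariant under the mapping class group. So it holds, with the same $\tau$, at every point of the given closed geodesic. As in the proof of Lemma 5, every nonzero class then has unbounded norm along this geodesic in at least one time direction. But an eigenvalue of modulus one provides a nonzero real class whose orbit under the monodromy is bounded. This is a contradiction.

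To construct the example, let $\varphi=(1+\sqrt5)/2$ and consider the golden L-shaped translation surface, which has genus two. Its Veech group contains

$$A=\begin{pmatrix}1&\varphi\\0&1\end{pmatrix},\qquad B=\begin{pmatrix}1&0\\\varphi&1\end{pmatrix}.$$

The group acts on $\mathrm H^1(S)$ by the sum of its defining representation and the Galois conjugate representation, which we denote by a prime [Mc].

Put $P=AB$ and $Q=AB^{-2}$. Their traces are $2+\varphi^2$ and $2-2\varphi^2$, so both are hyperbolic. The traces of $P'$ and $Q'$ are $2+\varphi^{-2}$ and $2-2\varphi^{-2}$. Thus $P'$ is hyperbolic and $Q'$ is elliptic. The order of $Q'$ is infinite, since that of $Q$ is.

In particular $P$ and $Q$ have no common power. As the Veech group is discrete, they have no common fixed point. For large $N$, the elements $P^N$ and $Q^N$ therefore generate a Schottky group.

Bi-infinite positive words in $P^N$ and $Q^N$ code a compact invariant set of the Teichmüller flow on this Teichmüller curve. Let $\mathbf m$ be the suspension of the $(\frac12,\frac12)$ Bernoulli measure. It is ergodic, and its geodesics have orientable foliations. Its support contains the closed geodesic of $Q^N$, whose action on $\mathrm H^1(S)$ has eigenvalues of modulus one.

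The Lyapunov exponents on the first summand of $\mathrm H^1(S)$ are $\pm1$. On the second summand, the group generated by $(P')^N$ and $(Q')^N$ is noncompact. It preserves no finite set of lines, because it contains an irrational rotation. By Furstenberg's theorem [Fu], the exponents on this summand are also nonzero.

Delecroix, Hubert and Lelièvre extended Zorich's deviation theorem to all ergodic measures on strata of abelian differentials [DHL, Theorem 2]. Their result says that, almost surely, the classes which grow subpolynomially along leaves are exactly those with nonpositive Lyapunov exponent. Hence $\dim F_0=2$. The same argument applies to the reversed flow, and so to the other end. □

*Remark.* In this example the manifolds almost surely have no gap, although every Lyapunov exponent is nonzero. Arbitrarily long runs of the letter $Q^N$ destroy the uniformity required by Proposition 5. The same effect was noted for random Heegaard splittings in [AAGLZ].
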